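\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\operatorname{Area}}
\newcommand{\Len}{\operatorname{Length}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Extrinsic Analysis of Minimal Ends]{Extrinsic Asymptotic Analysis\\
of Minimal Ends\\ with Logarithmically Bounded Height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Meeks' \emph{Standard Middle End Conjecture}: every middle end of a
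properly embedded minimal surface in $\R^3$ is $C^0$-asymptotic to a plane or to
a half-catenoid. Nothing is assumed about the genus, the curvature or the
multiplicity of the end. The same asymptotic description holds for the ends of
any properly immersed minimal surface in $\R^n$ whose height over a two-plane
grows at most logarithmically. The proof transplants radial functions to
extrinsic discs and controls the \emph{radial tangency} by the height. If the
height of a surface in $\R^3$ is bounded logarithmically on one side only, the
method gives a \emph{capacity estimate} which improves the classical test for
parabolicity by one power of the radius. This proves Meeks' \emph{Multiple-End
Recurrency Conjecture} for surfaces of at most cubic area growth, and in
particular for surfaces of bounded curvature.
\end{abstract}

\maketitle

\section{Introduction}

A properly immersed minimal surface in $\R^n$ is exhausted by its extrinsic discs
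$D_R=\{r<R\}$, where $r$ is the ambient distance to the origin. The tangency
$\mathcal T=\Vert\nabla r\Vert$ records how closely the surface follows the
radial directions. Markvorsen and Palmer \cite{MaP} showed how to exploit a lower
bound for $\mathcal T$. They solve a radial equation, transplant the solution to
the submanifold, and obtain estimates for volume, exit time and capacity from the
divergence theorem and the maximum principle.

Their tangency bound is pointwise and positive. No such bound exists on an end of
infinite genus, since there $r$ has critical points arbitrarily far out. We
also use radial functions, but with a bound in terms of the height of the surface, which remains useful
after integration, to study two conjectures of Meeks. Both appear
in the problem lists \cite{Me,MeP1,MeP2}.

\subsection{On a single end}
Let $M\subset\R^3$ be a connected, properly embedded minimal surface with more
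than one end. Its ends are linearly ordered by their heights over the limit
tangent plane at infinity \cite{FM}. An end which is neither the top end nor the
bottom end is a \emph{middle end}.

An annular end of $M$ is asymptotic to a plane or to a half-catenoid, by the work
of Collin \cite{Co} and Schoen \cite{Sc}. For a general middle end, Collin,
Kusner, Meeks and Rosenberg \cite{CKMR} proved that the area grows like
$m\pi R^2$ for an integer $m\geq1$. This leaves room for an end of infinite genus
whose $m$ sheets stay at different heights, or drift apart, while being joined by
infinitely many necks. The \emph{Standard Middle End Conjecture} asserts that
this does not happen: every middle end is $C^0$-asymptotic to a horizontal plane
or to an end of a catenoid, and to a plane if $M$ has two limit ends. We prove it
in Theorem \ref{thmA}.

\subsection{On the whole surface}
A surface is \emph{parabolic} if its compact subsets have zero capacity. For a
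complete surface this means that Brownian motion is recurrent. A classical
sufficient condition, see \cite[Section 7]{Gri} and \cite{MaP}, is
\begin{equation}\label{eqClassical}
\int^\infty\frac{R\,dR}{\A(D_R)}=\infty .
\end{equation}
The \emph{Multiple-End Recurrency Conjecture} asserts that every $M$ as above is
parabolic. This is known when $M$ has two limit ends \cite{CKMR}. In Theorem
\ref{thmB} we prove it under a condition which is weaker than
\eqref{eqClassical} by a factor $R$. We do not prove it in full.

\subsection{Outline of the paper}
Section \ref{secFirst} states the results for embedded surfaces in $\R^3$.
Sections \ref{secEarlier} and \ref{secExamples} contain the earlier theorems that
we use and some test examples. The tangency bound and the transplanted functions
are introduced in Section \ref{secTangency}. In Section \ref{secConfined} they
yield asymptotic means of functions on an end. The main result, Theorem
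\ref{thmMain}, is proved in Section \ref{secMain}, and Theorem \ref{thmA} is
deduced from it in Section \ref{secConseq}. Section \ref{secCap} contains the
capacity estimate and the proof of Theorem \ref{thmB}.

\section{The Results in Three-Space}\label{secFirst}

We write the points of $\R^n$ as $(x,z)\in\R^2\times\R^{n-2}$ and call $z$ the
\emph{height}. For $a,b\in\R^{n-2}$ the \emph{model end} is
\[
\mathcal C_{a,b}=\{(x,\,a\log|x|+b)\;:\;|x|\geq1\}.
\]
In $\R^3$ it is an end of a horizontal plane if $a=0$. Otherwise it is asymptotic
to a vertical half-catenoid of neck radius $|a|$. An end $E$ is
\emph{$C^0$-asymptotic} to $\mathcal C_{a,b}$ if the distance to
$\mathcal C_{a,b}$ tends to zero at infinity on $E$, and the distance to $E$
tends to zero at infinity on $\mathcal C_{a,b}$.

In this section and the next, $M\subset\R^3$ is a connected, properly embedded
minimal surface without boundary and with more than one end. It is rotated so
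that its limit tangent plane at infinity is horizontal.

\begin{theoremA}[See Theorem \ref{thmMain} for the general form]\label{thmA}
Every middle end of $M$ is $C^0$-asymptotic to a model end $\mathcal C_{a,b}$.
If the area of the end grows like $m\pi R^2$, then its vertical flux is
$2\pi ma$. Different middle ends have different pairs $(a,b)$. If $M$ has two
limit ends, then $a=0$ for every middle end.
\end{theoremA}

\begin{theoremA}[See Theorem \ref{thmCap} for the general form]\label{thmB}
The surface $M$ is parabolic if
\begin{equation}\label{eqCubic}
\int^\infty\frac{R^2\,dR}{\A(D_R)}=\infty .
\end{equation}
\end{theoremA}

Cubic area growth implies \eqref{eqCubic}. Together with Theorem
\ref{thmMR}(ii) below, this gives:

\begin{corollary}
If $M$ has bounded curvature, then $M$ is parabolic.
\end{corollary}

\begin{remark}
If $m=1$, Allard's regularity theorem shows that the end is a graph near
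infinity, and the asymptotics are classical. The new case of Theorem \ref{thmA}
is $m\geq2$, where neither curvature estimates nor a decomposition into sheets
are available. We do not decide whether such middle ends exist. The conjecture
concerns their shape, and Theorem \ref{thmA} determines it.
\end{remark}

\section{Earlier Results on Ends}\label{secEarlier}

The first two theorems are the only places where embeddedness enters. By a
\emph{barrier} we mean a minimal graph $z=w(x)$ over the exterior of a disc in
$\R^2$, with $|w|\leq C\log|x|$, which is either disjoint from $M$ or contained
in $M$.

\begin{theorem}[\cite{CHM,FM,CKMR}; see also \cite{MeP1}]\label{thmBarrier}
\leavevmode
\begin{enumerate}[(i)]
\item The surface $M$ has a barrier.
\item Every middle end of $M$ is represented by a proper subdomain with compact
boundary which lies between two barriers.
\item If $M$ has two limit ends, then every middle end has a representative in a
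horizontal slab.
\end{enumerate}
\end{theorem}

\begin{theorem}[Meeks and Rosenberg, \cite{MR1,MR2}]\label{thmMR}
\leavevmode
\begin{enumerate}[(i)]
\item Two disjoint, properly immersed minimal surfaces with compact boundary in
$\R^3$ have positive distance.
\item A connected, properly embedded minimal surface in $\R^3$ with bounded
curvature has $\A(D_R)\leq CR^3$ for $R\geq1$.
\end{enumerate}
\end{theorem}

Two-sided height bounds have been used before to control area and conformal type.
This was done in \cite{CKMR}, by Neel \cite{N}, and in all dimensions by Colding
and Minicozzi \cite{CM}. The area bound in Proposition \ref{propArea} is a known
result of this kind, and we reprove it because we need the weighted estimate that
comes with it.

Two further ideas are borrowed. Correcting a logarithm by the square of the
height, so as to make it superharmonic, is due to \cite{CKMR}. Counting heights
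by putting disjointly supported cutoff functions into a monotonicity formula is a
device used by Aryan and McWeeney \cite{AM} for hypersurfaces of $\R^4$. The main
new steps here are the logarithmically weighted estimates in Lemmas
\ref{lemMean} and \ref{lemPoint}, and their use on two successive levels in
Section \ref{secMain}.

\section{Test Examples}\label{secExamples}

\begin{example}\label{exPower}
For $m\geq2$ the complex curve $\{(\xi^m,\xi):\xi\in\mathbb C\}\subset\R^4$ is a
properly embedded minimal surface with one end, and $|z|=|x|^{1/m}$ on it. It is
not asymptotic to any model end. So the logarithmic height bound in Theorem
\ref{thmMain} cannot be replaced by $|z|\leq Cr^\alpha$ for any $\alpha>0$.
\end{example}

\begin{example}
Scherk's doubly periodic surface has bounded curvature and cubic area growth, and
it is transient \cite{MMT}. It has a single end. So \eqref{eqCubic} alone does
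not imply parabolicity.
\end{example}

\begin{example}
The following heuristic is not used in the proofs, but it explains our weights.
Let a catenoidal neck of radius $\varepsilon$, at distance $R$ from the origin,
join two sheets whose heights differ by $d$. Then $d\approx2\varepsilon\log R$,
and the neck contributes about $d^2/\log R$ to $\int\Vert\nabla z\Vert^2$. Finite
energy therefore allows infinitely many such necks. Finiteness of
$\int\log r\,\Vert\nabla z\Vert^2$ does not.
\end{example}

\section{Tangency Bounds and Transplanted Functions}\label{secTangency}

From now on $P$ is a connected, noncompact surface with compact, possibly empty,
boundary, and $X=(x,z):P\to\R^n$ is a proper minimal immersion. Gradients,
Laplacians and integrals are those of the induced metric. We put
\[
r=|X|,\qquad t=\log r,\qquad
\Vert\nabla z\Vert^2=\sum_j\Vert\nabla z_j\Vert^2 .
\]
The letter $C$ denotes constants which may depend on the surface and on the
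functions under discussion, but not on the radii.

\subsection{Radial functions}
Let $p\in\R^n$ and $\rho=|X-p|$. Minimality gives $\Delta\rho^2=4$, and hence
\begin{equation}\label{eqRadial}
\Delta F(\rho)=\Big(F''(\rho)-\frac{F'(\rho)}{\rho}\Big)\Vert\nabla\rho\Vert^2
+\frac{2F'(\rho)}{\rho}
\end{equation}
where $\rho>0$. In particular
$\Delta\log\rho=2(1-\Vert\nabla\rho\Vert^2)/\rho^2\geq0$.

\subsection{The height controls the tangency}

\begin{lemma}\label{lemTangency}
Where $r>0$ we have
\begin{equation}\label{eqTangency}
1-\mathcal T^2\leq2\Vert\nabla z\Vert^2+\frac{2|z|^2}{r^2},\qquad
0\leq\Delta t\leq\frac{4\Vert\nabla z\Vert^2}{r^2}+\frac{4|z|^2}{r^4}.
\end{equation}
If $q\in\R^2$ and $s=|x-q|$, then $\Delta s^2\leq4$, and where $s>0$,
\begin{equation}\label{eqLogs}
\Delta\log s\leq\frac{\Vert\nabla z\Vert^2}{s^2}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\Vert\nabla x\Vert^2+\Vert\nabla z\Vert^2=2$. So the normal components
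of an orthonormal horizontal pair $e_1,e_2$ satisfy
$|e_1^\perp|^2+|e_2^\perp|^2=\Vert\nabla z\Vert^2$. Thus
$|e^\perp|\leq\Vert\nabla z\Vert$ for every horizontal unit vector $e$, and
$|X^\perp|\leq r\Vert\nabla z\Vert+|z|$. Since
$1-\mathcal T^2=|X^\perp|^2/r^2$, this gives \eqref{eqTangency}.

Likewise $\Vert\nabla s\Vert^2\geq1-\Vert\nabla z\Vert^2$ and
$\Delta s^2=4-2\Vert\nabla z\Vert^2$. Insert these into
$s^2\Delta\log s=\frac12\Delta s^2-2\Vert\nabla s\Vert^2$.
\end{proof}

\subsection{A mean value formula}
The function that we transplant is the Green function of a flat disc minus a
multiple of its mean exit time function:
\[
\Gamma_R(\rho)=\log\frac R\rho-\frac12\Big(1-\frac{\rho^2}{R^2}\Big)
\quad\text{for }\rho\leq R,\qquad \Gamma_R(\rho)=0\quad\text{for }\rho\geq R .
\]
Both $\Gamma_R$ and $\Gamma_R'$ vanish at $R$, and
$0\leq\Gamma_R(\rho)\leq\log(R/\rho)$ for $\rho\leq R$. The resulting identity is
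a form of the mean value formula of \cite{MS}.

\begin{lemma}
Let $g\in C^2(P)$. Suppose that $g$ vanishes near $\partial P$, or that $\rho>R$
on $\partial P$. Then
\begin{equation}\label{eqMV}
\frac2{R^2}\int_{\rho<R}g=2\pi\sum_{X(y)=p}g(y)
+\int_{0<\rho<R}g\,\Delta\log\rho+\int\Gamma_R(\rho)\,\Delta g .
\end{equation}
\end{lemma}

\begin{proof}
On $\{0<\rho<R\}$ we have $\Delta\Gamma_R(\rho)=2/R^2-\Delta\log\rho$. Near a
preimage of $p$ the function $\Delta\log\rho$ is bounded, because
$|(X-p)^\perp|=O(\rho^2)$. Apply Green's formula on $\{\rho>\varepsilon\}$ and
let $\varepsilon\to0$.
\end{proof}

For $g=1$ this is the monotonicity formula: as long as the ball avoids
$X(\partial P)$, the quotient $\A\{\rho<R\}/R^2$ is nondecreasing in $R$. It is
at least $\pi$ if $p\in X(P)$.

\section{Logarithmically Confined Surfaces}\label{secConfined}

\begin{definition}
The surface $P$ is \emph{logarithmically confined} if $|z|\leq C\log r$ outside a
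compact set.
\end{definition}

We assume this throughout Sections \ref{secConfined} and \ref{secMain}.

\subsection{A corrector for the logarithm}

\begin{lemma}\label{lemCorrector}
The function $\omega=|z|^2/r+r^{-1/2}$ tends to zero at infinity, and
$\Delta\omega\geq r^{1/2}\Delta t$ outside a compact set.
\end{lemma}

\begin{proof}
The first claim is clear. By \eqref{eqRadial}, $\Delta r^{-1}\geq-2r^{-3}$.
Therefore
\[
\Delta\frac{|z|^2}{r}\geq\frac{2\Vert\nabla z\Vert^2}{r}
-\frac{4|z|\,\Vert\nabla z\Vert}{r^2}-\frac{2|z|^2}{r^3}
\geq\frac{\Vert\nabla z\Vert^2}{r}-\frac{6|z|^2}{r^3}.
\]
By \eqref{eqRadial} and \eqref{eqTangency},
\[
\Delta r^{-1/2}=r^{-5/2}\Big(\frac14-\frac54(1-\mathcal T^2)\Big)
\geq r^{-5/2}\Big(\frac14-\frac52\Vert\nabla z\Vert^2-\frac{5|z|^2}{2r^2}\Big).
\]
Since $|z|\leq C\log r$, for large $r$ we obtain
\[
\Delta\omega\geq\frac{\Vert\nabla z\Vert^2}{2r}+\frac1{8r^{5/2}}
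\geq r^{1/2}\Big(\frac{4\Vert\nabla z\Vert^2}{r^2}+\frac{4|z|^2}{r^4}\Big)
\geq r^{1/2}\Delta t . \qedhere
\]
\end{proof}

Fix a regular value $R_0\geq e^2$ of $r$ so large that $\{r\geq R_0\}$ avoids
$\partial P$, is not all of $P$, and lies in the region where Lemma
\ref{lemCorrector} applies. This set has finitely many components. None of them
is compact, because $\Delta r^2>0$.

Let $E$ be one of these components. Until the end of Section \ref{secMain}, all
integrals and extrinsic discs refer to $E$. We fix a smooth function
$\zeta:E\to[0,1]$ which vanishes near $\partial E$ and equals $1$ outside a
compact set. On $E$ the function
\begin{equation}\label{eqh}
h=t-2\omega\qquad\text{satisfies}\qquad -\Delta h\geq r^{1/2}\Delta t\geq0,
\end{equation}
and $h/t\to1$ at infinity. For $p=0$ and $g$ vanishing near $\partial E$, formula
\eqref{eqMV} reads
\begin{equation}\label{eqMV0}
\frac2{R^2}\int_{D_R}g=\int_{D_R}g\,\Delta t+\int\Gamma_R(r)\,\Delta g .
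\end{equation}

\begin{proposition}\label{propArea}
We have
\begin{equation}\label{eqDefect}
\int r^{1/2}\Delta t<\infty .
\end{equation}
The limit $m=\lim_{R\to\infty}\A(D_R)/(\pi R^2)$ exists and is positive and
finite, and $E$ has at most $9m$ ends. Moreover, if $|p|\geq4R_0$, then
\begin{equation}\label{eqLocalArea}
\A\{|X-p|<\sigma\}\leq C\sigma^2\qquad\text{for }0<\sigma\leq|p|/2,
\end{equation}
with $C$ independent of $p$.
\end{proposition}

\begin{proof}
The sublevel sets of $h$ are compact. If $\tau$ is a large regular value of $h$
and $\nu$ is the outer conormal, then
\[
\int_{h<\tau}(-\Delta h)=-\int_{h=\tau}\Vert\nabla h\Vert
-\int_{\partial E}\partial_\nu h\leq C .
\]
With \eqref{eqh} this proves \eqref{eqDefect}.

Take $g=\zeta$ in \eqref{eqMV0}. The function $\Delta\zeta$ has compact support
and integral zero, so $\int\Gamma_R\Delta\zeta\to-\int t\,\Delta\zeta$. Hence $m$
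exists and is finite.

If $|p|=R$, the ball of radius $R/2$ about $p$ meets $E$ inside $D_{3R/2}$. So
monotonicity gives \eqref{eqLocalArea}. It also shows that, for fixed $R_1$ and
large $R$, every unbounded component of $\{r>R_1\}$ has area at least $\pi R^2/4$
in $D_{3R/2}$. Thus there are at most $9m$ such components. There is at least
one, so $m>0$.
\end{proof}

It follows that $P$ has finitely many ends. We enlarge $R_0$ so that \emph{every
component $E$ has exactly one end}.

\subsection{Asymptotic means}
We treat bounded functions ($k=0$) and functions of logarithmic growth ($k=1$)
together.

\begin{lemma}\label{lemMean}
Let $k\in\{0,1\}$. Let $g\in C^2(E)$ vanish near $\partial E$, and suppose that
\[
|g|\leq Ct^k,\qquad\int t^{1-k}(\Delta g)^-<\infty .
\]
Then $\int t^{1-k}|\Delta g|<\infty$, and the limit
\[
\theta_k(g)=\lim_{R\to\infty}\frac1{\pi R^2(\log R)^k}\int_{D_R}g
\]
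exists. For $k=1$ we have $2\pi\theta_1(g)=\int\Delta g$.
\end{lemma}

\begin{proof}
By \eqref{eqDefect}, $g\,\Delta t$ is integrable. So \eqref{eqMV0} and the area
bound give
\begin{equation}\label{eqGammaBound}
\int\Gamma_R(r)\,\Delta g=O\big((\log R)^k\big).
\end{equation}
The functions $\Gamma_R(r)/\log R$ take values in $[0,1]$ and tend to $1$
pointwise. Since $(\Delta g)^-$ is integrable, Fatou's lemma shows that
$(\Delta g)^+$ is integrable too. Divide \eqref{eqMV0} by $\log R$. Dominated
convergence gives
\[
\lim_{R\to\infty}\frac2{R^2\log R}\int_{D_R}g=\int\Delta g .
\]
This proves the lemma for $k=1$.

For $k=0$ the same formula shows that $\int\Delta g=0$. Hence
$\int\Gamma_R\Delta g=-\int\Lambda_R\Delta g$, where
\[
\Lambda_R=\log R-\tfrac12-\Gamma_R(r)=
\begin{cases}t-r^2/(2R^2)&\text{if }r\leq R,\\[2pt]
\log R-\tfrac12&\text{if }r\geq R.\end{cases}
\]
For $R\geq R_0$ we have $0\leq\Lambda_R\leq t$, and $\Lambda_R\to t$ pointwise.
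By \eqref{eqGammaBound} and the hypothesis on $(\Delta g)^-$, the integrals
$\int\Lambda_R(\Delta g)^+$ are bounded. Fatou's lemma gives
$\int t\,(\Delta g)^+<\infty$. The right hand side of \eqref{eqMV0} now converges
by dominated convergence.
\end{proof}

The next lemma says that values taken on a small neck far out are still detected
by the asymptotic mean.

\begin{lemma}\label{lemPoint}
In Lemma \ref{lemMean}, suppose in addition that $g\geq0$ and that $\Delta g$ is
bounded. Then
\[
\limsup_{r\to\infty}\frac{g}{t^k}\leq9\,\theta_k(g).
\]
\end{lemma}

\begin{proof}
Let $y\in E$ with $R=r(y)$ large. Apply \eqref{eqMV} on $E$, with center $p=X(y)$
and radius $R/2$. Since $g\geq0$ and $\Delta\log\rho\geq0$,
\begin{equation}\label{eqPoint}
2\pi g(y)\leq\frac8{R^2}\int_{D_{3R/2}}g
+\int_{\rho<R/2}\log\frac R\rho\;|\Delta g| .
\end{equation}
The first term on the right is $(18\pi\theta_k(g)+o(1))(\log R)^k$.

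For the second term, fix $\delta\in(0,1)$ and use
$\log(R/\rho)\leq\log(R/\delta)+\log^+(\delta/\rho)$. The first summand
contributes at most
\[
\frac{\log(R/\delta)}{(\log(R/2))^{1-k}}\int_{r\geq R/2}t^{1-k}|\Delta g|
=o\big((\log R)^k\big),
\]
by Lemma \ref{lemMean}. By \eqref{eqLocalArea}, the second contributes at most
\[
\sup|\Delta g|\int_0^\delta\A\{\rho<\sigma\}\,\frac{d\sigma}{\sigma}
\leq C\delta^2 .
\]
Divide \eqref{eqPoint} by $2\pi(\log R)^k$. Let first $R\to\infty$ and then
$\delta\to0$.
\end{proof}

\subsection{A criterion for convergence}

\begin{proposition}\label{propLimit}
Let $k\in\{0,1\}$, and let $f$ be a smooth function on $E$ such that $f$ and
$t^k\Vert\nabla f\Vert^2$ are bounded. Suppose that for each
$\chi\in C^\infty(\R)$ there is a constant $C_\chi$ with
\begin{equation}\label{eqChain}
\big|\Delta\big(t^k\chi(f)\big)-t^k\chi''(f)\Vert\nabla f\Vert^2\big|
\leq C_\chi\,\Delta t .
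\end{equation}
Then $\int t\,\Vert\nabla f\Vert^2<\infty$, and $f$ has a limit at infinity.
\end{proposition}

\begin{proof}
Take first $g=\zeta t^kf^2$. Outside a compact set, \eqref{eqChain} gives
$\Delta g\geq2t^k\Vert\nabla f\Vert^2-C\Delta t$. By \eqref{eqDefect}, Lemma
\ref{lemMean} applies to $g$, and it yields
$\int t\,\Vert\nabla f\Vert^2<\infty$.

Now let $c_1,\dots,c_N$ be distinct limits of $f$ along divergent sequences in
$E$. Choose smooth functions $\chi_i:\R\to[0,1]$ with disjoint supports and
$\chi_i(c_i)=1$. Put $g_i=\zeta t^k\chi_i(f)$. Outside a compact set,
\[
|\Delta g_i|\leq C\big(t^k\Vert\nabla f\Vert^2+\Delta t\big).
\]
The right hand side is bounded, since $\Delta t\leq2/r^2$, and it is integrable
against $t^{1-k}$. So Lemma \ref{lemPoint} applies and gives
$1\leq9\theta_k(g_i)$ for each $i$. On the other hand $\sum_ig_i\leq t^k$, so
$\sum_i\theta_k(g_i)\leq m$. Hence $N\leq9m$, and the set of cluster values of
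$f$ at infinity is finite.

For a regular value $R>R_0$, the set $E_R=E\cap\{r\geq R\}$ has no compact
component. It is therefore connected, because $E$ has one end. The set of cluster
values is the decreasing intersection of the compact intervals
$\overline{f(E_R)}$. It is thus a nonempty interval. Being finite, it is a point.
\end{proof}

\section{Main Asymptotic Result}\label{secMain}

\begin{theorem}\label{thmMain}
Let $P$ be a connected, noncompact, properly immersed minimal surface in $\R^n$
with compact boundary, and suppose that $P$ is logarithmically confined. Then $P$
has finitely many ends. For each of them there are a representative $E$, an
integer $m\geq1$ and vectors $a,b\in\R^{n-2}$ with the following properties.
\begin{enumerate}[(i)]
\item On $E$ we have $z-a\log r\to b$ as $r\to\infty$, and
\[
\int_E\log r\;\Vert\nabla(z-a\log r)\Vert^2<\infty .
\]
\item $\A(E\cap D_R)/(\pi R^2)\to m$, and the vertical flux
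$\int_{E\cap\partial D_R}\partial_\nu z$ equals $2\pi ma$ for large regular $R$.
\item $E$ is $C^0$-asymptotic to $\mathcal C_{a,b}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $E$ be one of the one-ended components chosen in Section \ref{secConfined},
and fix a coordinate $z_j$ of the height.

\smallskip\noindent\emph{The logarithmic growth rate.}
The function $f=z_j/t$ is bounded, and so is
$t\Vert\nabla f\Vert^2=\Vert\nabla z_j-f\nabla t\Vert^2/t$. Since $z_j$ is
harmonic, the chain rule gives
\[
\Delta\big(t\chi(f)\big)=t\chi''(f)\Vert\nabla f\Vert^2
+\big(\chi(f)-f\chi'(f)\big)\Delta t .
\]
By Proposition \ref{propLimit} with $k=1$, $f$ tends to a limit $a_j$.

\smallskip\noindent\emph{The remainder is bounded.}
Put $u=z_j-a_jt$. Then $u=o(t)$ and $\Delta u=-a_j\Delta t$. By Lemma
\ref{lemCorrector} and \eqref{eqh}, for each $\varepsilon>0$ the two functions
\[
\pm u+|a_j|\,\omega-\varepsilon h
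\]
are subharmonic on $E$ and tend to $-\infty$ at infinity. They are therefore
bounded above by their maxima on $\partial E$. Letting $\varepsilon\to0$, we see
that $u$ is bounded.

\smallskip\noindent\emph{The constant term.}
The gradient of $u$ is bounded, and
\[
\Delta\chi(u)=\chi''(u)\Vert\nabla u\Vert^2-a_j\chi'(u)\Delta t .
\]
By Proposition \ref{propLimit} with $k=0$, $u$ tends to a limit $b_j$ and
$\int t\,\Vert\nabla u\Vert^2<\infty$. This proves (i).

\smallskip\noindent\emph{Multiplicity and flux.}
Consider the rescaled surfaces $R^{-1}X(E)$ as $R\to\infty$. On compact subsets
of $\R^n\setminus\{0\}$ they have bounded area, eventually no boundary, and
heights tending to zero. By Allard's compactness theorem for integral varifolds
and the constancy theorem \cite[Chapter 8]{Si}, every subsequence has a further
subsequence which converges there to the punctured horizontal plane with a
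constant integer multiplicity. Comparing areas of annuli shows that this
multiplicity is the number $m>0$ of Proposition \ref{propArea}.

Next apply Lemma \ref{lemMean} to $g=\zeta z_j$ with $k=1$. The integral
$\int\Delta g$ is the flux of $z_j$, and $\theta_1(g)=ma_j$ by (i). This proves
(ii).

\smallskip\noindent\emph{The end covers its model.}
Since $\log r-\log|x|\to0$ on $E$, part (i) shows that the distance to
$\mathcal C_{a,b}$ tends to zero on $E$. For the converse it suffices to show
that $\dist(q,x(E))\to0$ as $q\to\infty$ in $\R^2$.

Suppose not. Then there are $\eta>0$ and points $q$ with $R=|q|$ arbitrarily
large such that $s=|x-q|\geq\eta$ on $E$. For large $R$ the set
$Z=E\cap\{s\leq R/2\}$ is compact and avoids $\partial E$. Put $z_0=a\log R+b$.
By (i) we have $|z-z_0|\leq C_1$ on $Z$, with $C_1$ independent of $q$. By
\eqref{eqLogs} the function
\[
\log s-\frac{|z-z_0|^2}{2\eta^2}
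\]
is superharmonic on $Z$. The minimum principle gives $s\geq cR$ on $Z$, and hence
on $E$, where $c=\frac12\exp(-C_1^2/2\eta^2)$. So $R^{-1}X(E)$ misses a ball of
fixed radius $c$ centered on the horizontal unit circle. This contradicts the
convergence to the plane with positive multiplicity, and (iii) follows.
\end{proof}

\section{Consequences}\label{secConseq}

\begin{proof}[Proof of Theorem \ref{thmA}]
By Theorem \ref{thmBarrier}(ii), a middle end has a logarithmically confined
representative with compact boundary. Theorem \ref{thmMain} gives the asymptotics
and the flux. Two different middle ends have disjoint representatives. If they
had the same pair $(a,b)$, these would be at distance zero by Theorem
\ref{thmMain}(iii), contrary to Theorem \ref{thmMR}(i). If $M$ has two limit
ends, then $z$ is bounded on each middle end by Theorem \ref{thmBarrier}(iii),
and so $a=0$.
\end{proof}

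We also obtain a Liouville theorem in every codimension. By Example
\ref{exPower} it fails for every power growth of the height.

\begin{corollary}
A connected, properly immersed, logarithmically confined minimal surface in
$\R^n$ with no boundary and only one end lies in a horizontal plane.
\end{corollary}

\begin{proof}
The flux of the end vanishes by the divergence theorem, so $a=0$. Then $z\to b$
at infinity, and $z\equiv b$ by the maximum principle.
\end{proof}

\section{Capacity under a One-Sided Height Bound}\label{secCap}

We now take $n=3$ and $s=|x|$, and we assume only a lower bound for the height.
Extrinsic discs again refer to the whole surface $P$.

\begin{theorem}\label{thmCap}
Let $P$ be a connected, noncompact, properly immersed minimal surface in $\R^3$
with compact boundary. Suppose that $z\geq-a\log(2+s)$ for some $a\geq0$. Put
$A=a+1$ and $v=z+A\log(2+s)$. Then the sublevel sets of $v$ are compact. For all
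large $L$ there is a Lipschitz function $\psi_L:P\to[0,1]$, equal to $1$ on
$\{v\leq L\}$ and to $0$ on $\{v\geq2L\}$, such that
\begin{equation}\label{eqCap}
\int_P\Vert\nabla\psi_L\Vert^2\leq C\,\frac{\A(D_{4AL})}{L^3}.
\end{equation}
If \eqref{eqCubic} holds, then $P$ is parabolic.
\end{theorem}

\begin{proof}
We have $v\geq\log(2+s)$. So on $K=\{v\leq3L\}$ we have $\log(2+s)\leq3L$ and
$|z|\leq3AL$, and $K$ is compact. Define the $C^{1,1}$ functions
\[
\phi_L(s)=\begin{cases}\log L+\frac12(s^2/L^2-1)&\text{if }s\leq L,\\[2pt]
\log s&\text{if }s\geq L,\end{cases}
\qquad S=z+A\Big(\phi_L(s)-\frac{z^2}{2L^2}\Big).
\]
Lemma \ref{lemTangency} and the identity $\Delta z^2=2\Vert\nabla z\Vert^2$ give,
almost everywhere,
\begin{equation}\label{eqS}
\Delta S\leq\frac{2A}{L^2}\quad\text{where }s\leq L,\qquad
\Delta S\leq0\quad\text{where }s>L .
\end{equation}
For $L\geq2$ we have $|\phi_L(s)-\log(2+s)|\leq1+\log L$. Hence, for large $L$,
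\[
|S-v|\leq L/3\qquad\text{and}\qquad\Vert\nabla S\Vert\leq2\qquad\text{on }K .
\]

On $K$ put $\psi_L=\min\{1,\max\{0,\,5-3S/L\}\}$. This function is $1$ where
$v\leq L$ and $0$ where $2L\leq v\leq3L$. We extend it by zero. Almost everywhere,
$\Vert\nabla\psi_L\Vert^2=-\frac3L\langle\nabla\psi_L,\nabla S\rangle$. For large
$L$ we have $\psi_L=1$ on $\partial P$. Since $K\cap\{s\leq L\}\subset D_{4AL}$,
the divergence theorem and \eqref{eqS} give
\begin{align*}
\int_P\Vert\nabla\psi_L\Vert^2
&=\frac3L\Big(\int_P\psi_L\,\Delta S-\int_{\partial P}\partial_\nu S\Big)\\
&\leq\frac3L\Big(\frac{2A}{L^2}\A(D_{4AL})+2\Len(\partial P)\Big).
\end{align*}
By monotonicity, $\A(D_R)\geq cR^2$ for large $R$ and some $c>0$. This proves
\eqref{eqCap}.

Let $e_i$ be the right hand side of \eqref{eqCap} for $L=2^i$. Since $\A(D_R)$ is
nondecreasing, \eqref{eqCubic} implies $\sum_i1/e_i=\infty$. The gradients of the
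functions $\psi_{2^i}$ vanish almost everywhere outside the disjoint sets
$\{2^i<v<2^{i+1}\}$. Form the convex combination of
$\psi_{2^I},\dots,\psi_{2^J}$ with weights proportional to $1/e_i$. It has
compact support and equals $1$ on $\{v\leq2^I\}$. Its energy is at most
$\big(\sum_{i=I}^J1/e_i\big)^{-1}$, which tends to zero as $J\to\infty$. Hence
every compact set has zero capacity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Take a barrier $z=w(x)$ from Theorem \ref{thmBarrier}(i) and extend $w$
continuously to $\R^2$. For a large regular value $R$, the set $M\cap\{r\geq R\}$
has finitely many components, all noncompact. On each of them $z-w(x)$ is
positive, negative or identically zero.

Each component therefore satisfies the height bound of Theorem \ref{thmCap} after
a vertical translation and, if necessary, a reflection in a horizontal plane.
These motions do not affect \eqref{eqCubic}. So every component is parabolic.
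Extending the test functions on the components by $1$ over $D_R$, we conclude
that $M$ is parabolic.
\end{proof}

\end{document}
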